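\documentclass[12pt,fleqn]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal F}
\newcommand{\bS}{\mathbb S}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}

\begin{document}
\baselineskip=17pt

\title[Fremlin's problem]{Fremlin's problem and perfectly normal\\ products of compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 54D30, 54B10; secondary 03E05, 54F05, 54G20.}
\keywords{Perfectly normal compact space, double arrow, compact line, construction scheme.}

\begin{abstract}
We construct in ZFC zerodimensional compact spaces $K_0,K_1,\ldots$ such that the product
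\[ \bS\times K_0\times K_1\times K_2\times\ldots, \]
where $\bS$ is the double arrow, is perfectly normal, while every continuous map from any $K_i$ into a metric space has an uncountable fibre.

This settles in the negative Fremlin's problem on two-to-one preimages of metric compacta, and Przymusi\'nski's problem on perfectly normal products.
\end{abstract}

\maketitle

\section{Introduction}\label{i}

The double arrow $\bS$, that is $[0,1]\times\{0,1\}$ ordered lexicographically, is the classical example of a perfectly normal compact space that is not metrizable. It is very close to being metrizable, since the projection $q:\bS\to[0,1]$ is two-to-one, but the difference becomes visible in products. The square of a nonmetrizable compactum is never perfectly normal, by \v{S}ne\u{\i}der's theorem on $G_\delta$ diagonals. A product of two nonmetrizable compacta is never a continuous image of a compact line, by a theorem of Treybig \cite{Tr} and Ward. Mart\'{\i}nez-Cervantes and Plebanek \cite{MCP}, in proving a conjecture of Marde\v{s}i\'c, showed more generally that a product of $d$ nonmetrizable compacta and an infinite one is not a continuous image of a product of $d$ compact lines.

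It has long been asked whether perfect normality alone can force a compact space to behave like a compact line in these respects.

\begin{problem}[Fremlin]\label{i:1}
Is it consistent that every perfectly normal compact space admits a continuous, at most two-to-one map into a metric space?
\end{problem}

\begin{problem}[Przymusi\'nski]\label{i:2}
Is it consistent that whenever a product of two compact spaces is perfectly normal, one of the factors is metrizable?
\end{problem}

The first question is Problem DN of \cite{Fr}; both are discussed in the surveys \cite{Gr90,GM}. Counterexamples have been known under additional hypotheses such as CH, so the issue was whether the Proper Forcing Axiom gives a positive answer. In that form Problem \ref{i:1} is among the basis conjectures of Todor\v{c}evi\'c's address \cite{To98}. Of the six such conjectures listed in the introduction to the arXiv version of Moore's paper on L-spaces \cite{Mo}, it is the one left undecided there.

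There was evidence for a positive answer. Todor\v{c}evi\'c \cite{To99} proved the assertion of \ref{i:1} for Rosenthal compacta. Gruenhage \cite{Gr89} showed under PFA that every uncountable cometrizable space has an uncountable subspace which is metrizable or embeds into the Sorgenfrey line, and Farhat \cite{Fa} obtained the same conclusion, under Suslin's Hypothesis, for subspaces of zerodimensional monotonically normal compacta.

We show that the answer to both problems is negative.

\begin{theorem}\label{i:3}
There are, in ZFC, zerodimensional compact spaces $K_i$, $i<\omega$, such that
\begin{enumerate}[(a)]
\item the product $\bS\times\prod_{i<\omega}K_i$ is perfectly normal and hereditarily separable;
\item every continuous map from $K_i$ into a metric space has a fibre of size continuum.
\end{enumerate}
\end{theorem}

Let us sketch the argument for a single factor $K$. A point of $K$ is a run of a certain automaton which rewrites finite words indexed by countable ordinals, see Section \ref{k}. Given a closed set $C\sub K$, we have to show that membership in $C$ depends on countably many coordinates. A countable elementary submodel containing $C$ gives rise to (discontinuous) maps $K\to K$ that preserve $C$; we call them reflections. The automaton is designed so that, on a club of levels $\delta$, some reflection does nothing but place one special symbol at $\delta$ and erase the rest. Two such reflections, at levels $\xi<\eps$, carry the colour of $\xi$ to the level $\eps$, see Section \ref{r}. Every colour occurs stationarily often, and colours are programs which the automaton executes. In this way we can steer points of $C$ into any required open set, see Section \ref{p}.

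The combinatorial frame of the construction is Velleman's simplified morass \cite{Ve}, in the form of Todor\v{c}evi\'c's construction scheme \cite{To17}. The idea of reading a stationary colouring off a finite set of ordinals attached to a pair comes from \cite{To87} and \cite{Mo}. Reflections are a topological form of the coheirs of model theory, and passing to their limits along $\omega_1$ was suggested by Balogh's argument in \cite{Ba}.

\section{Finite approximations of countable ordinals}\label{s}

We rely on the following theorem of ZFC, see \cite{Ve} and \cite{To17}.

\begin{theorem}\label{s:1}
There are integers $0\le \ell_n<m_n$, with $m_0=1$ and $m_{n+1}=2m_n-\ell_n$, and families $\cF_n$ of $m_n$-element subsets of $\omega_1$, such that
\begin{enumerate}[(a)]
\item every finite subset of $\omega_1$ is contained in a member of $\bigcup_n\cF_n$;
\item if $F,G\in\cF_n$ then $F\cap G$ is an initial segment of both $F$ and $G$;
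\item every $F\in\cF_{n+1}$ is a union of three consecutive blocks $R<F^0<F^1$, where $|R|=\ell_n$ and $R\cup F^0,R\cup F^1\in\cF_n$.
\end{enumerate}
\end{theorem}

We refer to countable ordinals as {\em levels} and to natural numbers as {\em times}. Each level $\alpha$ belongs to some $F\in\cF_n$, and the set $(\alpha)_n=F\cap(\alpha+1)$ does not depend on the choice of $F$. These sets increase with $n$, their union is $\alpha+1$, and
\[ (\eta)_n=(\alpha)_n\cap(\eta+1)\quad\mbox{for }\eta\in(\alpha)_n.\]
Put $p_n(\alpha)=|(\alpha)_n|-1$, and $\rho(\eta,\alpha)=\min\{n:\eta\in(\alpha)_n\}$ for $\eta\le\alpha$.

Say that at time $n$ the level $\alpha$ is {\em central} if $p_{n+1}(\alpha)<\ell_n$, {\em left} if $\ell_n\le p_{n+1}(\alpha)<m_n$, and {\em right} otherwise. If $\alpha$ is not right then $(\alpha)_n=(\alpha)_{n+1}$. If $\alpha$ is right then $(\alpha)_n$ is obtained from $(\alpha)_{n+1}$ by removing all the left levels; we say that they are {\em dropped} at time $n$. Two consequences will be used constantly.
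\begin{enumerate}[(F1)]
\item If $\eta\in(\alpha)_n$ then, at any time $j\ge n$, $\eta$ is central or lies on the same side as $\alpha$.
\item If $p_n(\alpha)=p_n(\beta)$ then, at any time $j<n$, $\alpha$ and $\beta$ are both central, both left or both right, and the increasing bijection $(\alpha)_n\to(\beta)_n$ maps $(\alpha)_j$ onto $(\beta)_j$.
\end{enumerate}

Fix $r\in 2^\omega$, regarded as a sequence of the words `left' and `right'. A level {\em errs} at time $n$ if it is not central and its side is different from $r(n)$. Let $b_n(\eta)$ be the least $j\le n$ such that $\eta$ does not err at any time in $[j,n)$. We call $b_n(\eta)$ the {\em blank} of $\eta$ at time $n$. It depends only on $r|n$ and $p_n(\eta)$. If $\alpha$ does not err at time $n$ then, for $\eta\in(\alpha)_{n+1}$,
\begin{equation}\label{e:blank}
b_{n+1}(\eta)=n+1\mbox{ if $\eta$ is dropped},\qquad b_{n+1}(\eta)=b_n(\eta)\mbox{ otherwise.}
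\end{equation}
By (F1), the levels that err only finitely often form an initial segment of $\omega_1$.

\begin{lemma}\label{s:2}
Suppose that $\alpha\ne\bar\alpha$, $p_n(\alpha)=p_n(\bar\alpha)$ and $\gamma\in(\alpha)_n\cap(\bar\alpha)_n$. Then there are times $n=t_0<\ldots<t_l$ and levels
\[\alpha=\alpha_0>\ldots>\alpha_l,\qquad \bar\alpha=\bar\alpha_0>\ldots>\bar\alpha_l=\alpha_l,\]
with the following properties.
\begin{enumerate}[(a)]
\item For $i\le l$ we have $\gamma\in(\alpha_i)_{t_i}$ and $\bar\alpha_i\in(\bar\alpha)_{t_i}$.
\item For $i<l$ we have $p_j(\alpha_i)=p_j(\bar\alpha_i)$ whenever $j<t_{i+1}$, and $(\alpha_{i+1})_{t_{i+1}}$ is the set of those elements of $(\alpha_i)_{t_{i+1}}$ that are central at time $t_{i+1}-1$.
\item If $r$ is such that $\bar\alpha$ does not err from time $n$ on then, for $i<l$, the only time in $[t_i,t_{i+1})$ at which $\alpha_i$ errs is $t_{i+1}-1$, and it does err then.
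\item If $\delta\in(\alpha)_n$ and $\bar\delta\in(\bar\alpha)_n$ are distinct and $p_n(\delta)=p_n(\bar\delta)$ then $\alpha_l<\min(\delta,\bar\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $p_{t_i}(\alpha_i)=p_{t_i}(\bar\alpha_i)$ and $\gamma\in(\alpha_i)_{t_i}\cap(\bar\alpha_i)_{t_i}$. We stop if $\alpha_i=\bar\alpha_i$. Otherwise $p_t(\alpha_i)\neq p_t(\bar\alpha_i)$ for large $t$; let $t_{i+1}$ be the first such $t$. At time $t_{i+1}-1$ one of the two levels is left and the other is right, so $\gamma$ is central by (F1). Let $\alpha_{i+1}$ and $\bar\alpha_{i+1}$ be the largest elements of $(\alpha_i)_{t_{i+1}}$ and $(\bar\alpha_i)_{t_{i+1}}$ that are central at this time. They satisfy the inductive assumption. The levels decrease, so the process stops, and (a), (b) hold.

In (c), the level $\bar\alpha_i$ does not err from time $t_i$ on, by (a) and (F1). It remains to note that $\alpha_i$ behaves like $\bar\alpha_i$ before time $t_{i+1}-1$, and lies on the opposite side at that time.

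For (d), it follows from (F2) by induction that for every $i$ either $\alpha_i<\delta$ and $\bar\alpha_i<\bar\delta$, or else $\delta$ and $\bar\delta$ occupy the same place in $(\alpha_i)_{t_i}$ and $(\bar\alpha_i)_{t_i}$. The latter is impossible for $i=l$.
\end{proof}

\section{The compact spaces}\label{k}

We define by recursion finite sets $\Gamma_n$ of {\em cores} and $\Sigma_n$ of {\em symbols}. A {\em word of rank $j$} is a function $\{0,\ldots,m_j-1\}\to\Sigma_j$. The set $\Gamma_n$ consists of
\begin{itemize}
\item the {\em timers} $0,1,\ldots,n$;
\item the {\em junctions} $J_k$ and the {\em switches} $S_k$, where $k=\infty$ or $k$ is a key of rank $<n$.
\end{itemize}
A symbol from $\Sigma_n$ is a core from $\Gamma_n$ together with, for each $j<n$, at most one word of rank $j$, called its {\em load} of rank $j$. A {\em key} is a word in which the core of every symbol is a timer. We identify cores with symbols without loads, so that $\Gamma_n\sub\Sigma_n\sub\Sigma_{n+1}$ and blanks are symbols. A {\em mark} is a symbol whose core is not a timer.

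There are countably many keys. Splitting $\omega_1$ into countably many stationary sets, we get functions $\kappa_i$, $i<\omega$, from $\omega_1$ into the set of keys such that
\begin{equation}\label{e:col}
\{\xi:\kappa_i(\xi)=c_i\mbox{ for all }i\in I\}\mbox{ is stationary}
\end{equation}
for every finite $I\sub\omega$ and all keys $c_i$. Let $\kappa$ be any one of these functions.

We now describe the rule which, given $r$, $n$ and $\alpha$, turns $u:(\alpha)_{n+1}\to\Sigma_{n+1}$ into a function $(\alpha)_n\to\Sigma_n$; we call this the step at time $n$. Note that the automaton runs from large times to small ones. For $\xi\in(\alpha)_n$, to {\em put a symbol at $\xi$} means to give that symbol to $\xi$ and the blank $b_n(\beta)$ to every later $\beta\in(\alpha)_n$. To {\em write a word $v$ from $\xi$ on} means to give the symbol $v(p_n(\beta))$ to every $\beta\in(\alpha)_n\sm\xi$.

\begin{definition}\label{k:1}
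A level $\eta\in(\alpha)_{n+1}$ is {\em active} in each of the following cases:
\begin{enumerate}[({A}1)]
\item $\eta\in(\alpha)_n$ and $\eta$ errs at time $n$;
\item $\eta\in(\alpha)_n$, $\eta$ does not err at time $n$, and $u(\eta)\notin\Sigma_n$;
\item $\eta$ is dropped, $\alpha$ does not err at time $n$, and $u(\eta)$ is not the unloaded timer $n+1$.
\end{enumerate}
If no level is active then the result is $u|(\alpha)_n$. Otherwise let $\eta$ be the least active level and $\eta^+=\min((\alpha)_n\sm\eta)$. The elements of $(\alpha)_n$ below $\eta$ keep their symbols, and the remaining ones are treated as follows.
\begin{enumerate}[(R1)]
\item In case (A2), if the core of $u(\eta)$ is $J_k$ with $k$ of rank $n$, write $k$ from $\eta$ on.
\item In case (A2), if the core of $u(\eta)$ is in $\Gamma_n$, then $u(\eta)$ has a load $v$ of rank $n$. Give $\eta$ the symbol $u(\eta)$ with that load removed. If $\eta<\alpha$, let $\xi$ be the next element of $(\alpha)_n$. Write $v$ from $\xi$ on if $\xi$ errs at time $n$, and put $J_\infty$ at $\xi$ if it does not.
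\item In case (A3), if the core of $u(\eta)$ is a junction $J_k\in\Gamma_n$, look for the first $\zeta\in(\alpha)_{n+1}$ above $\eta$ such that $u(\zeta)$ is a mark. If there is none, put $J_k$ at $\eta^+$. If there is one, let $c=k'$ when the core of $u(\zeta)$ is $S_{k'}$, and $c=\kappa(\eta)$ when it is a junction; replace $c$ by $\infty$ if its rank is $\ge n$. If $\zeta\le\eta^+$, put $J_c$ at $\eta^+$. If $\zeta>\eta^+$, put $J_k$ at $\eta^+$ and then replace the blank at $\zeta$ by $S_c$.
\item In all other cases put $J_\infty$ at $\eta^+$.
\end{enumerate}
\end{definition}

If $\beta\in(\alpha)_n$ then a level $\le\beta$ is active for $\alpha$ if and only if it is active for $\beta$. By inspection, the step for $\beta$ is then the restriction of the step for $\alpha$. Hence all these steps combine to a single map $P^r_n:\Sigma_{n+1}^{\omega_1}\to\Sigma_n^{\omega_1}$. The restriction of $P_n^r(u)$ to $(\alpha)_n$ depends only on $r|(n+1)$ and $u|(\alpha)_{n+1}$. If $\alpha$ errs at time $n$ then only the central levels of $(\alpha)_{n+1}$ are read. It follows that
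\[ K=\Big\{(r,x_0,x_1,\ldots)\in 2^\omega\times\prod_n\Sigma_n^{\omega_1}:\ x_n=P_n^r(x_{n+1})\mbox{ for every }n\Big\} \]
is a zerodimensional compact space. We write $K_i$ for the space obtained from $\kappa=\kappa_i$.

The first coordinate of $x\in K$ is denoted by $r^x$; errors, blanks and active levels for $x$ refer to $r^x$ and to the functions $x_n$. Two points {\em agree below $\delta$} if they have the same first coordinate and the same values $x_n(\eta)$ for all $n$ and $\eta<\delta$. Clearly,
\begin{equation}\label{e:err}
\parbox{0.8\textwidth}{if $x,y$ agree below $\alpha$ and $\alpha$ errs infinitely often then $x,y$ agree below $\alpha+1$.}
\end{equation}

Given $v:(\alpha)_n\to\Sigma_n$ and $j\ge n$, the {\em padding} of $v$ to time $j$ is its extension to $(\alpha)_j$ which gives every new level $\eta$ the timer $\rho(\eta,\alpha)$. If $\alpha$ does not err in $[n,j)$ then the steps at times $j-1,\ldots,n$ turn this padding back into $v$, no level being active.

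\begin{definition}\label{k:2}
A point $x\in K$ is {\em quiet at $\delta$ from time $n$} if at every time $j\ge n$ the level $\delta$ does not err and no level of $(\delta)_{j+1}\cap\delta$ is active. If, in addition, $\delta\in(\alpha)_n$ and $\alpha$ does not err from time $n$ on then $(\alpha,n)$ is a {\em window for $x$ at $\delta$}. We say that $x$ is {\em quiet at $\delta$} if it is so from some time.
\end{definition}

These notions depend only on the part of $x$ below $\delta$. If $x$ is quiet at $\delta$ from time $n$ and $j\ge n$ then, on $(\delta)_j\cap\delta$, the function $x_j$ coincides with the padding of $x_n|(\delta)_n$. Moreover, $x$ is quiet from time $j$ at every $\xi\in(\delta)_j$; in particular, it is quiet at all levels below $\delta$.

In the same situation, the step at time $j\ge n$ changes the core at $\delta$ only if that core is not in $\Gamma_j$. In that case a junction becomes a timer, while a timer or a switch becomes $J_\infty$. So there are at most two changes, and the core of $x_j(\delta)$ has a constant value $\sigma$ for large $j$. We call $\sigma$ the {\em head of $x$ at $\delta$}. It is the core of $x_j(\delta)$ for every $j\ge n$ such that $\sigma\in\Gamma_j$.

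\begin{lemma}\label{k:3}
For every $\delta$ there are continuum many points of $K$ that are quiet at $\delta$ and agree below $\delta$. Consequently, every continuous map from $K$ into a metric space has a fibre of size at least continuum.
\end{lemma}

\begin{proof}
Take $r$ for which $\delta$ never errs, and any sequence of words $v_j$ of rank $j$. Define $u_n$ on $(\delta)_n$ by letting $u_n(\eta)=\rho(\eta,\delta)$ for $\eta<\delta$, and letting $u_n(\delta)$ be $J_\infty$ with the loads $v_j$, $j<n$. The step at time $n$ turns $u_{n+1}$ into $u_n$. By compactness there is $x\in K$ with $r^x=r$ and $x_n|(\delta)_n=u_n$ for all $n$. This point is quiet at $\delta$, and its part below $\delta$ does not depend on the words $v_j$. The last assertion follows, since a continuous map into a metric space depends on countably many coordinates.
\end{proof}

\begin{lemma}\label{k:4}
If $x$ is not quiet at $\delta$ and $y\in K$ agrees with $x$ below $\delta+1$ then $y=x$.
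\end{lemma}

\begin{proof}
If $\delta$ errs infinitely often then so does every larger level, and we apply (\ref{e:err}) inductively. Otherwise, at infinitely many times $n$ there is an active level in $(\delta)_{n+1}$. Call such a time a {\em slide} if (R3) is used and there is no mark above the least active level in $x_{n+1}|(\delta)_{n+1}$.

At a slide, the last mark of $x_{n+1}|(\delta)_{n+1}$ lies strictly below the last mark of $x_n|(\delta)_n$. At a time with no active level the marks do not move. As there is no infinite decreasing sequence of ordinals, infinitely many times $n$ have an active level in $(\delta)_{n+1}$ and are not slides.

Fix $\alpha>\delta$. At any such time $n$ for which $\delta\in(\alpha)_n$, the result of the step on the whole of $(\alpha)_n$ is determined by the symbols at levels $\le\delta$. Hence $x_n=y_n$ on $(\alpha)_n$ for infinitely many $n$, and therefore for all $n$.
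\end{proof}

\begin{lemma}\label{k:5}
If $x$ is quiet at $\delta$ then the sets
\[U(x,\alpha,n)=\{y\in K:\ r^y|n=r^x|n,\ y_n=x_n\mbox{ on }(\alpha)_n\},\]
where $(\alpha,n)$ is a window for $x$ at $\delta$, form a local base at $x$.
\end{lemma}

\begin{proof}
We have $U(x,\beta,j)\sub U(x,\alpha,n)$ whenever $j\ge n$ and $\alpha\in(\beta)_j$, so this family of clopen sets is directed. Its intersection is $\{x\}$ by (\ref{e:err}).
\end{proof}

We close the section by following the evolution of some simple strings of symbols. Let $\tau$ be the restriction of $y_n$, where $y\in K$, to a nonempty final segment of $(\alpha)_n$. Say that $\tau$ is
\begin{itemize}
\item {\em pure} if it is an unloaded junction followed by blanks;
\item {\em double} if it arises from a pure string by replacing one blank with $J_\infty$ or with an unloaded switch;
\item {\em spent} if it is a nonempty string without marks, possibly followed by $J_\infty$ and blanks.
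\end{itemize}

\begin{lemma}\label{k:6}
Let $y\in K$, $\xi\le\alpha$ and $\tau_j=y_j|((\alpha)_j\sm\xi)$. Suppose that at time $n$ the level $\alpha$ does not err and no level of $(\alpha)_{n+1}\cap\xi$ is active.
\begin{enumerate}[(a)]
\item If $\tau_{n+1}$ is pure and its first symbol is in $\Gamma_n$ then $\tau_n$ is pure with the same first symbol.
\item If $\tau_{n+1}$ is pure, double or spent then $\tau_n$ is of one of these three kinds. If in this case $\tau_n$ is double then so is $\tau_{n+1}$, and the second mark moves from its level $\zeta$ to $\min((\alpha)_n\sm\zeta)$.
\item If the first level of $\tau_{n+1}$ is dropped and its core is in $\Gamma_n$ then $\tau_n$ is pure or double. If that core is a timer then $\tau_n$ is pure and begins with $J_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
No level of $(\alpha)_n$ errs. By (\ref{e:blank}), a blank is never active, and remains a blank if it is copied. Now (a) and (c) are immediate from (R3) and (R4).

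For (b), the case with no active level is clear, so consider the least active level. If it carries the first symbol of a pure or double string then the result is spent under (R1), pure under (R4), and under (R3) it is pure or is double with the second mark in its old place. If it carries the second mark of a double string, or the mark of a spent string, then $J_\infty$ is put at $\eta^+$. If it lies in the unmarked initial part of a spent string then (R2) or (R4) applies, and the result is spent or pure.
\end{proof}

\section{Reflections}\label{r}

Throughout this section $I\sub\omega$ is finite. Our aim is to show that one can insert arbitrary keys into points of a closed set without leaving that set.

\begin{theorem}\label{r:1}
Let $C\sub\bS\times\prod_{i\in I}K_i$ be closed. There are arbitrarily large $\eps<\omega_1$ with the following property. Whenever $(b,(s^i))\in C$, every $s^i$ is quiet at $\eps$, and $c_i$ are keys, there is $(b',(z^i))\in C$ such that $q(b')=q(b)$ and, for every $i\in I$, the point $z^i$ agrees with $s^i$ below $\eps$ and has the head $J_{c_i}$ at $\eps$.
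\end{theorem}

The proof needs some preparation. By a {\em model} we mean a countable elementary submodel of $H(\theta)$, for a fixed large regular $\theta$, which contains the sequences $(\cF_n)$ and $(\kappa_i)$. Let $Z$ be the topological sum of $\bS$ and the spaces $K_i$, $i\in I$. The letter $K$ stands for any one of these $K_i$.

\begin{definition}\label{r:2}
A {\em reflection} for a model $N$ is a function $w:Z\to Z$ such that
\[(wx^1,\ldots,wx^k)\in\overline{A\cap N}\]
whenever $A\in N$, $A\sub Z^k$ and $(x^1,\ldots,x^k)\in A$.
\end{definition}

Each of these requirements defines a closed subset of the compact space $Z^Z$, and finitely many of them can be met simultaneously by elementarity. So reflections exist. A reflection preserves every closed subset of $Z^k$ that belongs to $N$. In particular, $q(wb)=q(b)$ for $b\in\bS$, and if $x\in K$ then $wx$ is a point of $K$ that agrees with $x$ below $\delta=N\cap\omega_1$. If $(\alpha,n)$ is a window for $x$ at $\delta$ then we call
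\[(wx)_n|((\alpha)_n\sm\delta)\]
the {\em tail} of $wx$ in that window.

For such a window, write $F=(\delta)_n\cap\delta$. We say that $(s,\bar\delta,\bar\alpha)$, where $s\in K$, is an {\em $n$-copy} of $(x,\delta,\alpha)$ if $(\bar\alpha,n)$ is a window for $s$ at $\bar\delta$, and
\[ p_n(\bar\alpha)=p_n(\alpha),\quad(\bar\delta)_n\cap\bar\delta=F,\quad r^s|n=r^x|n,\quad s_n|F=x_n|F.\]
The set of $n$-copies belongs to $N$ and contains $(x,\delta,\alpha)$ itself.

The next lemma says that a reflection does essentially the same thing to all quiet points.

\begin{lemma}\label{r:3}
Let $w$ be a reflection for $N$, and $\delta=N\cap\omega_1$. Suppose that $(\alpha,n)$ is a window at $\delta$ for both $x,x'\in K$, and $(\delta)_n\neq\{\delta\}$. Then the tails of $wx$ and $wx'$ in this window have the same first symbol, and have marks at the same levels.
\end{lemma}

\begin{proof}
By the definition of a reflection there are $s,s',\bar\delta,\bar\alpha\in N$ such that $(s,\bar\delta,\bar\alpha)$ and $(s',\bar\delta,\bar\alpha)$ are $n$-copies of $(x,\delta,\alpha)$ and $(x',\delta,\alpha)$, respectively, and
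\[ s_n=(wx)_n,\quad s'_n=(wx')_n\quad\mbox{on }(\alpha)_n.\]
Note that $\bar\alpha<\delta$. Apply Lemma \ref{s:2} with $\gamma=\max((\delta)_n\cap\delta)$.

Call two strings on the same set of levels {\em similar} if, at every level where they differ, both carry an unloaded timer $\le n$ and there is a mark at some earlier level. We show by downward induction on $j$ that
\[ (*)\quad s_j\mbox{ and }s'_j\mbox{ are similar on }(\alpha_i)_j\sm(\gamma+1),\]
where either $i=l$ and $j=t_l$, or $i<l$ and $t_i\le j<t_{i+1}$. For $j=n$ this gives the lemma.

Consider $j=t_l$. By \ref{s:2}(a) and (d), every $\eta\in(\alpha_l)_{t_l}\sm(\gamma+1)$ lies in $(\bar\delta)_{t_l}\sm(\bar\delta)_n$. Both $s$ and $s'$ are quiet at $\bar\delta$ from time $n$, so $s_{t_l}(\eta)=s'_{t_l}(\eta)=\rho(\eta,\bar\delta)$.

Now consider the step for $\alpha_i$ at a time $j\in[t_i,t_{i+1})$. By \ref{s:2}(c), the same levels of $(\alpha_i)_j$ err for $s$ and for $s'$. The strings which are read above $\gamma$ are similar by the inductive assumption; for $j=t_{i+1}-1$ this is so because only $(\alpha_{i+1})_{t_{i+1}}$ is read. No level $\le\gamma$ is active, since $\gamma\in(\bar\delta)_n\cap\bar\delta$. The rules do not distinguish between unloaded timers $\le n$. Hence the least active level, if any, is the same for $s$ and $s'$, and the same rule is applied with the same data.

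New differences can therefore come only from newly written blanks, and these always follow a newly written mark. Let $\xi\in(\alpha_i)_j$ and let $\bar\xi$ occupy the same place in $(\bar\alpha_i)_j\sub(\bar\alpha)_j$. Then $b_j(\xi)=b_j(\bar\xi)$. By (\ref{e:blank}), for both $r^s$ and $r^{s'}$ this number equals $\rho(\bar\xi,\bar\alpha)$ if $\bar\xi\notin(\bar\alpha)_n$, and is at most $n$ otherwise. So $(*)$ is preserved.
\end{proof}

By Lemma \ref{r:3}, the head of $wx$ at $\delta$ is the same for all $x\in K$ that are quiet at $\delta$. We call it the {\em head of $w$} on $K$. Suppose that this head $\sigma$ is a junction. We say that $w$ is {\em short} on $K$ if, for every $x\in K$ and every window $(\alpha,n)$ for $x$ at $\delta$ with $\sigma\in\Gamma_n$, the tail of $wx$ is pure or double. If all these tails are pure then $w$ is {\em pure} on $K$.

\begin{lemma}\label{r:4}
If $w$ is short on $K$, with the head $\sigma$, then there is $\zeta(w)<\omega_1$ with the following property. Whenever $(\alpha,n)$ is a window for $x\in K$ at $\delta$, $\sigma\in\Gamma_n$ and $\zeta(w)\le\beta\in(\alpha)_n$, the tail of $wx$ has no mark above $\beta$.
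\end{lemma}

\begin{proof}
If $w$ is pure, take $\zeta(w)=\delta$. Otherwise the tail of some $wx'$ in some window $(\zeta,n')$ with $\sigma\in\Gamma_{n'}$ is double; we take $\zeta(w)=\zeta$. By Lemma \ref{k:6}(a), the tail of $wx'$ in $(\zeta,j)$ is double for every $j\ge n'$.

Let $x,\alpha,n,\beta$ be as in the statement. For large $j$, the pair $(\zeta,j)$ is also a window for $x$, and $\zeta\in(\alpha)_j$. By Lemma \ref{r:3}, the tail of $wx$ in $(\alpha,j)$ then has its second mark at a level $\le\zeta\le\beta$. By Lemma \ref{k:6}(b), this mark does not move past $\beta$ down to time $n$.
\end{proof}

Given $C$ as in Theorem \ref{r:1}, fix a continuous increasing chain $(N_\xi)_{\xi<\omega_1}$ of models containing $C$, such that $E=\{\xi:N_\xi\cap\omega_1=\xi\}$ is a club. By a reflection at $\xi\in E$ we mean a reflection for $N_\xi$.

Let $w_\xi$ be a reflection at $\xi$ for every $\xi$ in an uncountable set $S\sub E$. If $\delta$ is a limit point of $S$, call any element of the nonempty set
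\[\bigcap_{\beta<\delta}\overline{\{w_\xi:\xi\in S,\ \beta<\xi<\delta\}}\sub Z^Z\]
a {\em limit at $\delta$}. By continuity of the chain, it is a reflection at $\delta$.

\begin{lemma}\label{r:5}
Suppose that all the $w_\xi$, $\xi\in S$, have the same head $\sigma$ on $K$. Then, for club many $\delta$, every limit $w$ at $\delta$ satisfies the following on $K$.
\begin{enumerate}[(a)]
\item Either $w$ is short or its head is a timer.
\item If all the $w_\xi$ are short then either $w$ is pure or its head is a timer.
\item If $\sigma$ is a timer then $w$ is pure.
\item If all the $w_\xi$ are pure then $w$ is pure, with the head $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta$ be a limit point of $S$. In case (b) we also require that $\zeta(w_\xi)<\delta$ for $\xi\in S\cap\delta$. Let $(\alpha,n)$ be a window for $x\in K$ at $\delta$. We can find $\xi\in S\cap\delta$ such that, writing $y=w_\xi x$ and $\rho(\xi,\delta)=j+1$, we have
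\[ y_n=(wx)_n\mbox{ on }(\alpha)_n,\qquad(\delta)_n\cap\delta\sub\xi,\qquad j\ge n,\qquad\sigma\in\Gamma_j.\]
Put $\tau_t=y_t|((\alpha)_t\sm\xi)$. Then $\tau_n$ is the tail of $wx$ in $(\alpha,n)$. On the other hand, $(\alpha,j+1)$ is a window for $x$ at $\xi$, and $\tau_{j+1}$ is the tail of $w_\xi x$ in that window. Its first level $\xi$ has the core $\sigma$ and is dropped at time $j$. Since $y$ agrees with $x$ below $\xi$, Lemma \ref{k:6} applies at all times from $j$ down to $n$.

By \ref{k:6}(c) and (b), the string $\tau_n$ is pure, double or spent. As this holds for all windows, we get (a). In case (b), $\tau_{j+1}$ is pure or double and has no mark above $\delta$, by Lemma \ref{r:4}. Since the first level of $\tau_n$ is $\delta$, it follows from \ref{k:6}(b) that $\tau_n$ is not double, which gives (b). Finally, (c) follows from \ref{k:6}(c) and (a), and (d) follows from \ref{k:6}(a).
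\end{proof}

\begin{proof}[Proof of Theorem \ref{r:1}]
Start with arbitrary reflections at all $\xi\in E$. Pass to an uncountable subfamily on which the head on each $K_i$, $i\in I$, is constant, and take limits at the points of a club given by Lemma \ref{r:5} for all $i\in I$. Repeat this operation. By \ref{r:5}, after three rounds the reflections are pure on every $K_i$. After the fourth round we have a club $D\sub E$ and reflections $w_\xi$, $\xi\in D$, that are pure on each $K_i$, with a head $J_{k_i}$ not depending on $\xi$.

By (\ref{e:col}) there are arbitrarily large $\eps\in D$ such that, for every choice of keys $c_i$, the set
\[T=\{\xi\in D\cap\eps:\ \kappa_i(\xi)=c_i\mbox{ for all }i\in I\}\]
is cofinal in $\eps$. Fix such an $\eps$, and let $(b,(s^i))$ and $(c_i)$ be as in the statement. For $\xi\in T$, applying $w_\eps\circ w_\xi$ to all the coordinates of $(b,(s^i))$ gives a point of $C$. We check that any accumulation point of these points, as $\xi\in T$ tends to $\eps$, is as required. Only the assertion about heads needs a proof.

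We fix $i$ and omit it from the notation. Let $n$ be so large that $s$ is quiet at $\eps$ from time $n$ and $J_k,J_c\in\Gamma_n$. Take $\xi\in T$ with $(\eps)_n\cap\eps\sub\xi$, and put $y=w_\xi s$, $z=w_\eps y$. It is enough to show that $z_n(\eps)=J_c$.

Write $\rho(\xi,\eps)=j+1$, so that $j\ge n$. For $t\ge j+1$ the pair $(\eps,t)$ is a window for $s$ at $\xi$, so $y_t$ reads on $(\eps)_t\sm\xi$ as $J_k$ followed by blanks. Therefore $y$ is quiet at $\eps$ from time $j+1$. It follows that $z_{j+1}$ reads on $(\eps)_{j+1}\sm\xi$ as
\[J_k,\ \mbox{blanks},\ J_k.\]
No level below $\xi$ is active at times $\ge n$, since $z$ agrees with $s$ below $\xi$. At time $j$ the level $\xi$ is dropped and (R3) applies with the key $\kappa(\xi)=c$. The result is either the single symbol $J_c$ at $\eps$, or
\[J_k,\ \mbox{blanks},\ S_c.\]
By (R3), the same alternative holds after each of the following steps, down to time $n$. As $(\eps)_n\sm\xi=\{\eps\}$, we get $z_n(\eps)=J_c$.
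\end{proof}

\section{Perfect normality of products}\label{p}

We first show that one key suffices to send a copy of a point into a given neighbourhood.

\begin{lemma}\label{p:1}
Let $(\alpha,n)$ be a window for $x\in K$ at $\delta$, and let $\eps\in(\delta)_n\cap\delta$ be such that $x_n$ has no mark on $(\delta)_n\cap[\eps,\delta)$. Let $(s,\bar\delta,\bar\alpha)$ be an $n$-copy of $(x,\delta,\alpha)$ with $\bar\alpha<\delta$. Then $s$ is quiet at $\eps$, and there is a key $c$ such that every $z\in K$ which agrees with $s$ below $\eps$ and has the head $J_c$ at $\eps$ belongs to $U(x,\alpha,n)$.
\end{lemma}

\begin{proof}
Since $\eps\in(\bar\delta)_n$, the point $s$ is quiet at $\eps$ from time $n$. Apply Lemma \ref{s:2} with $\gamma=\eps$; then $\eps\le\alpha_l<\delta$.

We define strings $v^i:(\alpha_i)_{t_i}\to\Sigma_{t_i}$, starting from $v^0=x_n|(\alpha)_n$. Given $v^i$ with $i<l$, put $j=t_{i+1}-1$ and let $u^i$ be the padding of $v^i$ to time $j$. Choose a word of rank $j$ which begins with the string $u^i$. Let $v^{i+1}$ be the restriction of $u^i$ to $(\alpha_{i+1})_{j+1}$, with that word added as the load of rank $j$ at the last level $\alpha_{i+1}$.

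Suppose that $r^z=r^s$ and $z_{t_{i+1}}$ extends $v^{i+1}$. At time $j$ the level $\alpha_i$ errs, and the least active level is $\alpha_{i+1}$, which is the last central one. By (R2), $z_j$ extends $u^i$. Since $\alpha_i$ does not err in $[t_i,j)$, it follows that $z_{t_i}$ extends $v^i$. As $r^s|n=r^x|n$, we conclude that
\[(**)\quad\mbox{if }r^z=r^s\mbox{ and }z_{t_l}\mbox{ extends }v^l\mbox{ then }z\in U(x,\alpha,n).\]

Below $\eps$, the string $v^l$ coincides with the padding of $x_n|(\eps)_n$, and hence with $s_{t_l}$. From $\eps$ on it has no marks, because $\alpha_l<\delta$. So there is a key $c$ of rank $t_l$ such that $c(p_{t_l}(\beta))=v^l(\beta)$ for all $\beta\in(\alpha_l)_{t_l}\sm\eps$.

Let $z$ be as in the statement. Then the core of $z_{t_l+1}(\eps)$ is $J_c$, and $\eps$ is the least active level in the step for $\alpha_l$ at time $t_l$. By (R1), $z_{t_l}$ extends $v^l$, and $(**)$ applies.
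\end{proof}

\begin{theorem}\label{p:2}
For every $d$, each closed subset of $\bS\times K_0\times\ldots\times K_{d-1}$ is a separable $G_\delta$ set.
\end{theorem}

\begin{proof}
Let $C$ be such a set. Take models $M_0\in M_1\in\ldots\in M_{d+1}$ with $C\in M_0$, and put $\delta_e=M_e\cap\omega_1$.

\smallskip
\noindent{\sc Claim.} If $(a,(y^i))\in C$ and $x^i\in K_i$ agrees with $y^i$ below $\delta_{d+1}$ for every $i<d$, then $(a,(x^i))\in\overline{C\cap M_{d+1}}$.
\smallskip

The Claim shows that $C$ is separable. It also shows that $C$ is the preimage of a closed subset of $\bS\times Y$, where $Y$ is the metrizable compactum obtained by forgetting all levels $\ge\delta_{d+1}$. The space $\bS\times Y$ is hereditarily Lindel\"of, being a product of a hereditarily Lindel\"of space and a second countable one. So $C$ is a $G_\delta$ set, and it remains to prove the Claim.

The sets $I_e=\{i<d: x^i\mbox{ is quiet at }\delta_e\}$ decrease with $e$, so $I_{e-1}=I_e$ for some $1\le e\le d+1$. Write $I=I_e$, $M=M_e$ and $\delta=\delta_e$. Let $V\times\prod_{i<d}U_i$ be a clopen neighbourhood of $(a,(x^i))$.

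If $i\notin I$ then, by Lemma \ref{k:4} and compactness, $x^i=y^i$ and this point has a local base of clopen sets that involve only levels $\le\delta_{e-1}$. So we may assume that $U_i\in M$. If $a\in M$, we may likewise assume that $V\in M$. Consider the points of $C$ whose $i$th coordinate lies in $U_i$ for every $i\notin I$ and, in case $a\in M$, whose coordinate in $\bS$ lies in $V$. Let $C'$ be the projection of this set to $\bS\times\prod_{i\in I}K_i$. Then $C'$ is closed and belongs to $M$. By elementarity, it suffices to find a point of $C'\cap M$ in $V\times\prod_{i\in I}U_i$.

Let $n_0$ be such that all $x^i$, $i\in I$, are quiet at $\delta$ from time $n_0$. By elementarity there is $\eps<\delta$ as in Theorem \ref{r:1} for $C'$, with $(\delta)_{n_0}\cap\delta\sub\eps$. By Lemma \ref{k:5} there are $n\ge n_0$ and windows $(\alpha^i,n)$ for $x^i$ at $\delta$ such that
\[\eps\in(\delta)_n\quad\mbox{and}\quad U(x^i,\alpha^i,n)\sub U_i\mbox{ for }i\in I.\]
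By the choice of $n_0$ and $\eps$, $x^i_n$ has no mark on $(\delta)_n\cap[\eps,\delta)$.

Let $B$ be the set of those $b\in\bS$ for which there are $(b,(s^i))\in C'$ and levels $\bar\delta,\bar\alpha^i$ such that $(s^i,\bar\delta,\bar\alpha^i)$ is an $n$-copy of $(x^i,\delta,\alpha^i)$ for every $i\in I$. Then $B\in M$, and $a\in B$, as witnessed by the points $y^i$. Since $\bS$ is hereditarily separable, $B\cap M$ is dense in $B$. If $a\in M$, put $b=a$. If $a\notin M$ then $q(b)\ne q(a)$ for all $b\in\bS\cap M$, so we can choose $b\in B\cap M$ close enough to $a$ to have $q^{-1}(q(b))\sub V$.

Take witnesses $s^i,\bar\delta,\bar\alpha^i\in M$ for $b\in B$, and let $c_i$ be the keys given by Lemma \ref{p:1}. By the choice of $\eps$ and elementarity, there is $(b',(z^i))\in C'\cap M$ as in Theorem \ref{r:1}. Then $b'\in V$, and $z^i\in U_i$ for $i\in I$ by Lemma \ref{p:1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{i:3}]
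By Theorem \ref{p:2}, the finite products $\bS\times\prod_{i<d}K_i$ are perfectly normal, hence hereditarily Lindel\"of and first countable. Their closed subsets are separable, so by first countability they are hereditarily separable. Both hereditary properties pass from the finite subproducts to a countable product, and this gives (a). Part (b) follows from Lemma \ref{k:3}, as a separable first countable Hausdorff space has size at most continuum.
\end{proof}

\begin{corollary}\label{p:3}
Problems \ref{i:1} and \ref{i:2} have negative answers.
\end{corollary}

Our last result shows how far the examples are from ordered spaces.

\begin{corollary}\label{p:4}
The perfectly normal compactum $X=\prod_{i<\omega}K_i$ is not a continuous image of a closed subspace of a finite product of compact lines. Moreover, every compact line which is a continuous image of a closed subspace of $X$ is metrizable.
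\end{corollary}

\begin{proof}
By \cite[Corollary 2.6 and Theorem 2.8]{MCP}, a continuous image of a closed subspace of a product of $d$ compact lines has free dimension at most $d$. By \cite[Theorem 3.1]{MCP}, a product of $d$ nonmetrizable compacta and an infinite compactum has free dimension at least $d+1$. This gives the first assertion.

Let $L$ be a compact line as in the second assertion. By Theorem \ref{i:3}, $L$ is separable and $\bS\times L$ is hereditarily Lindel\"of. If $L$ is not metrizable then it has an uncountable set $A$ of nonisolated points that have immediate predecessors. By separability there is a strictly increasing function $f:A\to[0,1]$. Then
\[\{((f(t),0),t):t\in A\}\]
is an uncountable discrete subspace of $\bS\times L$, as witnessed by the open sets $(\leftarrow,(f(t),0)]\times[t,\rightarrow)$. This is a contradiction.
\end{proof}

\end{document}
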